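# A polynomial induced grid minor theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every graph of maximum degree at most Δ and treewidth at least $Ck^{160}\Delta^{215}$ contains the $k\times k$ grid as an induced minor, where $C$ is an absolute constant. In previous bounds, either the dependence on Δ was exponential or the exponent of Δ grew with $k$. The result follows from an induced version of the degree-3 treewidth sparsifier of Chekuri and Chuzhoy. The main new tool is a layering obtained from Brouwer's fixed-point theorem. It also shows that bounded-degree graphs with hereditary separators of size $O(n^{1-\delta})$ have asymptotic dimension at most $\lfloor 1/\delta\rfloor+1$, which is sharp.

## 1. Introduction

A graph $H$ is an *induced minor* of $G$ if it can be obtained from $G$ by deleting vertices and contracting edges. Graphs are simple, and finite unless stated otherwise. Throughout, $\Delta\ge1$.

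Treewidth polynomial in $k$ forces a $k\times k$ grid minor [6]. For induced minors, the threshold must also depend on the maximum degree, as complete graphs show.

### Previous results

Let $G$ have maximum degree Δ.

* Korhonen [11] proved that if $G$ has no $k\times k$ grid as an induced minor, then $\mathrm{tw}(G)=O(k^{10}+2^{\Delta^5})$.
* Bonnet, Hodor, Korhonen and Masařík [4] proved that $\mathrm{tw}(G)\le\Delta^{f(h,t)}$ if $G$ excludes an $h$-vertex planar graph as an induced minor and also excludes $K_{t,t}$ as a subgraph. They asked whether, without the $K_{t,t}$ assumption, the treewidth is at most
$$\text{(a) }\Delta^{f(h)},\qquad \text{(b) }f(h)\Delta^{h^{O(1)}},\qquad \text{(c) }f(h)\Delta^{O(1)},\qquad \text{(d) }f(h)\Delta .$$
* In October 2026, Hickingbotham, Illingworth, Micek and Walczak [10, Theorem 1.6] proved (a). Their exponent comes from a dimension bound that is exponential in $h$.

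### New results

We prove (b) and (c), with $f$ a polynomial.

**Theorem 1.** There is an absolute constant $C$ such that every graph with maximum degree at most Δ and treewidth at least $Ck^{160}\Delta^{215}$ contains the $k\times k$ grid as an induced minor.

Every $h$-vertex planar graph $H$ is a minor of a grid of side $O(h)$ [16]. It is therefore an induced minor of the 1-subdivision of that grid, which is an induced subgraph of a grid of twice the side. So Theorem 1 gives
$$\mathrm{tw}(G)=O(h^{160}\Delta^{215})$$
for $H$-induced-minor-free graphs $G$. We have not optimised the exponents, and we do not prove the linear bound (d).

Our starting point is the result of Chekuri and Chuzhoy [5] that the maximum degree of any graph can be lowered to three while losing only a polylogarithmic factor in treewidth. Their sparsifier deletes edges. When some induced minor, planar or not, is excluded, we show that deleting vertices is enough.

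**Theorem 2 (induced degree-3 sparsifier).** There is an absolute constant $C$ with the following property. Let $G$ have maximum degree at most Δ and treewidth $w$, and suppose that $G$ excludes some $h$-vertex graph as an induced minor. Then $G$ has an induced subgraph $G^*$ of maximum degree at most 3 with
$$\mathrm{tw}(G^*)+1\ \ge\ \frac{w+1}{C\,h^{74}\Delta^{212}\,(\log_2(w+2))^{C}} .$$

The proof has a second consequence. A *balanced separator* of an $n$-vertex graph is a vertex set whose removal leaves components with at most $2n/3$ vertices.

Bonamy et al. [3] asked whether every class of polynomial expansion has bounded asymptotic dimension. Polynomial expansion is equivalent to all subgraphs having balanced separators of size $O(n^{1-\delta})$ for some $\delta>0$ [9]. Bounded asymptotic dimension is known for minor-free classes and classes of polynomial growth [3], and for sphere intersection graphs [7]. We answer the question for all classes of bounded degree, with the optimal bound.

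**Theorem 3.** Let $0<\delta<1$ and $B,\Delta\ge1$. Consider the class of all graphs, finite or infinite, that have maximum degree at most Δ and in which every finite $n$-vertex induced subgraph has a balanced separator of size at most $Bn^{1-\delta}$. This class has asymptotic dimension at most $\lfloor1/\delta\rfloor+1$. For every δ, this value is attained for suitable $B$ and Δ.

### Method

Korhonen [11] introduced the following way to apply the Chekuri–Chuzhoy sparsifier to induced subgraphs; see also [4]. Contract small connected clusters, sparsify the contracted graph, and undo the contraction, keeping as little of each cluster as possible. One such round repairs the degrees inside the clusters and costs a factor of about the cluster size. A polynomial bound follows if an *absolute constant* number of rounds suffices, with clusters of *polynomial* size. We show that four rounds suffice.

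We build the clusters from separators. In the graphs we consider, one can delete a random set, containing each vertex with probability at most ε, so that the remaining components have bounded size [8]. However, this size must be exponential in $1/\varepsilon$ even for binary trees, which is too large for our purpose.

The new ingredient, Lemma 6, finds a layering in which the size is polynomial in $1/\varepsilon$ inside every band of a few consecutive layers. Ball carving and the Lovász Local Lemma then give the required clusters.

### Results used

**Theorem A (Chekuri–Chuzhoy [5, Theorem 1.1]).** There is a constant $c\ge 1$ such that, with $\lambda(w)=c(\log_2(w+2))^c$, every nonempty graph of treewidth $w$ has a subgraph $F$ of maximum degree at most 3 with $\mathrm{tw}(F)+1\ge(w+1)/\lambda(w)$.

They construct a topological minor, and $F$ is its subdivision in the given graph.

**Theorem B (Korhonen–Lokshtanov [12]).** If an $n$-vertex graph $G$ of maximum degree at most Δ excludes an $h$-vertex graph $H$ as an induced minor, then $G$ has a balanced separator of size $O(h^3\sqrt{\Delta n})$.

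This follows from their bound $O\big(\min(\log n,h^2)\sqrt{h+|E(H)|}\sqrt{|E(G)|}\big)$.

**Theorem C (Korhonen [11], for Δ = 3).** A graph of maximum degree at most 3 with no $k\times k$ grid as an induced minor has treewidth $O(k^{10})$.

**Lovász Local Lemma.** Suppose each of finitely many events has probability at most $P$ and is mutually independent of all but at most $d$ of the others. If $eP(d+1)\le1$, then with positive probability none of them occurs.

## 2. Fragmenting a graph

Let $J$ be a graph, $U\subseteq V(J)$ a finite set, and $L\ge1$ a real number. A set $X\subseteq U$ **$L$-fragments** $U$ if every component of $J[U\setminus X]$ has at most $L$ vertices. In that case $X\cap U'$ also $L$-fragments $U'$, for every $U'\subseteq U$.

For $B\ge1$ and $0<\delta<1$, call $J$ **$(B,\delta)$-fragmentable** if, for every finite $U\subseteq V(J)$ and every $L\ge1$, some set of size at most $BL^{-\delta}|U|$ $L$-fragments $U$. This property passes to induced subgraphs.

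The two lemmas in this section also hold for infinite graphs. The first is the standard argument of Lipton and Tarjan [15].

**Lemma 4.** Suppose every finite $n$-vertex induced subgraph of $J$ has a balanced separator of size at most $Bn^{1-\delta}$. Then $J$ is $(c_\delta B,\delta)$-fragmentable, where $c_\delta=1/(1-(2/3)^\delta)$.

*Proof.* Start with $J[U]$. While some component has $n>L$ vertices, delete from it a balanced separator of size at most $Bn^{1-\delta}$, and charge $Bn^{-\delta}$ to each of its $n$ vertices. The components in which a fixed vertex is charged, listed from last to first, have sizes greater than $L,\ \tfrac32L,\ (\tfrac32)^2L,\dots$. So each vertex is charged at most $c_\delta BL^{-\delta}$ in total. ∎

The power $G^r$ has vertex set $V(G)$, and two distinct vertices are adjacent in it if their distance in $G$ is at most $r$.

**Lemma 5.** Let $G$ be $(B,\delta)$-fragmentable with maximum degree at most Δ. Let $r\ge1$ and $s=\lfloor r/2\rfloor$. Then $G^r$ is $((\Delta+1)^{2s}B,\delta)$-fragmentable.

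*Proof.* Given $U$ and $L$, let $U'$ be the set of vertices within distance $s$ of $U$ in $G$. Choose a set $X'$ that $L$-fragments $U'$ in $G$, with
$$|X'|\le BL^{-\delta}|U'|\le BL^{-\delta}(\Delta+1)^s|U|.$$
Let $X$ consist of the vertices of $U$ within distance $s$ of $X'$ in $G$. Then $|X|\le(\Delta+1)^s|X'|$.

Suppose $u,v\in U\setminus X$ are joined by a path of length at most $r$ in $G$. Every vertex of this path is within distance $s$ of $u$ or of $v$, so the path lies in $U'\setminus X'$. Hence each component of $G^r[U\setminus X]$ lies inside one component of $G[U'\setminus X']$. ∎

## 3. A layering from a fixed point

We want to assign heights to the vertices so that a vertex that is often deleted when fragmenting the set $\{\text{height}\ge i\}$ has height well above $i$. This requirement is circular, because raising a vertex changes the sets to be fragmented. A fixed-point argument resolves the circularity.

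**Lemma 6 (layering lemma).** Let $J$ be a finite graph in which every closed neighbourhood has at most $D$ vertices. Let $b\ge1$ be an integer, let $0<\varepsilon\le1$, and put
$$\eta=\frac{\varepsilon}{4(2D)^b}.$$
Suppose that every $U\subseteq V(J)$ is $L$-fragmented by some set of size at most $\eta|U|$. Then there is a function $\varphi:V(J)\to\mathbb Z_{\ge0}$ with the following properties.

1. $|\varphi(u)-\varphi(v)|\le1$ for every edge $uv$.
2. For each $i\in\mathbb Z$, define the band $W_i=\{v: i\le\varphi(v)<i+b\}$. There is a random set $X_i\subseteq W_i$ that always $L$-fragments $W_i$ and satisfies $\Pr[v\in X_i]\le\varepsilon$ for every $v\in W_i$.

*Proof.* Write $V=V(J)$, $n=|V|$ and $q=1/(2D)$. Choose an integer $N\ge1$ with $nq^N<1$. For every $U\subseteq V$, fix a set $X(U)$ that $L$-fragments $U$ and has size at most $\eta|U|$. Define
$$\mathcal K=\Big\{y=(y_0,\dots,y_N):\ y_j\in[0,1]^V\ \text{ and }\ \sum_{v\in V}y_j(v)\le\eta nq^j\ \text{ for all } j\Big\}.$$
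This is a nonempty compact convex subset of a Euclidean space.

For $y\in\mathcal K$ and $\theta\in[\varepsilon/2,\varepsilon]$, put
$$\varphi_{y,\theta}(v)=\max\Big(\{0\}\cup\{\,j+b-\mathrm{dist}_J(u,v):\ 0\le j\le N,\ u\in V,\ y_j(u)\ge\theta\,\}\Big),$$
$$U_i(y,\theta)=\{v:\varphi_{y,\theta}(v)\ge i\}.$$
Terms with infinite distance are ignored. The values of $\varphi_{y,\theta}$ at adjacent vertices differ by at most 1.

*Step 1: the sets $U_i$ shrink geometrically.* We claim that
$$|U_i(y,\theta)|\le nq^i\qquad\text{for all } i\ge0. \tag{1}$$
This is trivial for $i=0$. For $i\ge1$, the set $U_i(y,\theta)$ is the union, over $j\ge i-b$, of the balls of radius $j+b-i$ around the vertices $u$ with $y_j(u)\ge\theta$. For each $j$ there are at most $2\eta nq^j/\varepsilon$ such vertices, and a ball of radius $s$ has at most $D^s$ vertices. Substituting $s=j+b-i$ and using $qD=1/2$, we get
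$$|U_i(y,\theta)|\le\frac{2\eta n}{\varepsilon}\,q^{i-b}\sum_{s\ge0}(qD)^s=\frac{4\eta(2D)^b}{\varepsilon}\,nq^i=nq^i .$$

*Step 2: a continuous self-map of $\mathcal K$.* Let θ be uniformly distributed on $[\varepsilon/2,\varepsilon]$. For $0\le i\le N$ and $v\in V$, define
$$\Psi(y)_i(v)=\Pr_\theta\big[v\in X(U_i(y,\theta))\big].$$
By (1),
$$\sum_v\Psi(y)_i(v)=\mathbb E_\theta\,|X(U_i(y,\theta))|\le\eta nq^i,$$
so Ψ maps $\mathcal K$ into $\mathcal K$.

The sets $U_i(y,\theta)$ depend only on the set $\{(j,u):y_j(u)\ge\theta\}$. For $y,y'\in\mathcal K$, this set is the same for $y$ and $y'$ unless θ lies between $y_j(u)$ and $y'_j(u)$ for some pair $(j,u)$. That event has probability at most $(2/\varepsilon)\|y-y'\|_1$. So every coordinate of Ψ is Lipschitz. By Brouwer's fixed-point theorem, there is $y\in\mathcal K$ with $\Psi(y)=y$.

*Step 3: the layering.* For this $y$, let $\varphi=\varphi_{y,\varepsilon}$. Property 1 holds.

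Fix $0\le i\le N$. For every $\theta\le\varepsilon$ we have $\varphi_{y,\theta}\ge\varphi$, and hence $W_i\subseteq U_i(y,\theta)$. Therefore the random set
$$X_i=W_i\cap X(U_i(y,\theta))$$
always $L$-fragments $W_i$. For $v\in W_i$,
$$\Pr[v\in X_i]=\Psi(y)_i(v)=y_i(v).$$
If $y_i(v)\ge\varepsilon$, then taking $j=i$ and $u=v$ in the definition of φ gives $\varphi(v)\ge i+b$. This contradicts $v\in W_i$. So $y_i(v)<\varepsilon$, as required.

For $i>N$, the band $W_i$ is empty by (1). For $i<0$, we have $W_i\subseteq W_0$, and we take $X_i=X_0\cap W_i$. ∎

## 4. Colouring with small monochromatic components

The random sets in Lemma 6 may have long-range correlations. We next replace them by random sets with limited dependence. We use the ball carving of Linial and Saks [14], in a pseudometric defined by the random set itself. Krauthgamer and Lee [13] combined ball carving with the Local Lemma for graphs of polynomial growth; see also [2].

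**Lemma 7.** Let $R\ge1$ be an integer and $L\ge1$, and suppose that
$$p:=\frac{1+\ln(2LR)}{R}<1 .$$
Let $W\subseteq V(J)$ be finite. Suppose a random set $X$ always $L$-fragments $W$ and contains each vertex with probability at most $1/(8R)$. Then there are independent random variables $(\xi_u)_{u\in W}$, a set $Z\subseteq W$ determined by them, and fixed sets $S(v)\subseteq W$ with $v\in S(v)$, such that:

1. every component of $J[Z]$ has at most $2L$ vertices;
2. $\Pr[v\notin Z]\le p$ for every $v\in W$;
3. the event $v\in Z$ depends only on $(\xi_u)_{u\in S(v)}$;
4. for every $v\in W$, at most $2L$ vertices $v'\in W$ satisfy $S(v)\cap S(v')\neq\emptyset$.

*Proof.* Partition $W$ into the components of $J[W\setminus X]$ and the singletons of $X$. All classes of this random partition have size at most $L$. Define
$$d(u,v)=4R\cdot\Pr[\,u\text{ and }v\text{ lie in different classes}\,].$$
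This is a deterministic pseudometric on $W$. Adjacent vertices lie in different classes only if one of them is in $X$, so
$$d(u,v)\le1\quad\text{for every edge } uv \text{ of } J[W]. \tag{2}$$
If $d(u,v)\le2R$, then $u$ lies in the class of $v$ with probability at least $1/2$. The expected size of that class is at most $L$, so
$$|\{u\in W:d(u,v)\le2R\}|\le2L\quad\text{for every } v\in W. \tag{3}$$
Put $S(v)=\{u\in W:d(u,v)\le R\}$. Property 4 follows from (3) and the triangle inequality.

Let $\gamma=\ln(2LR)/R\in(0,1)$. Take independent variables $\xi_u$ with $\Pr[\xi_u=j]=\gamma(1-\gamma)^j$ for $j=0,1,2,\dots$, and put $r_u=\min(\xi_u,R)$.

Say that $u$ *reaches* $v$ if $d(u,v)\le r_u$. Equivalently, $u\in S(v)$ and $\xi_u\ge\lceil d(u,v)\rceil$. Fix a linear order on $W$, and let $c(v)$ be the first vertex that reaches $v$. It exists because $v$ reaches itself. Define
$$Z=\{v\in W:\ d(c(v),v)+1\le r_{c(v)}\}.$$
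Property 3 is immediate.

For property 1, let $v,v'\in Z$ be adjacent. By (2), $c(v)$ reaches $v'$ and $c(v')$ reaches $v$. By the minimality of both choices, $c(v)=c(v')$. So $c$ takes a single value $u$ on each component of $J[Z]$. That component lies in $S(u)$, which has at most $2L$ vertices by (3).

For property 2, note that $v\notin Z$ implies at least one of the following:

* $\xi_{c(v)}=\lceil d(c(v),v)\rceil$;
* $\xi_u>R$ for some $u\in S(v)$.

For $u\in S(v)$, the event $c(v)=u$ is the intersection of $\{\xi_u\ge\lceil d(u,v)\rceil\}$ with an event that does not involve $\xi_u$. Since the geometric distribution is memoryless, the first alternative has probability γ. The second has probability at most $2L(1-\gamma)^{R+1}\le2Le^{-\gamma R}=1/R$. These two bounds sum to $p$. ∎

A vertex colouring, not necessarily proper, has **clustering** $\ell$ if every monochromatic component has at most $\ell$ vertices.

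**Theorem 8.** Let $0<\delta<1$, let $m=\lfloor1/\delta\rfloor+1$, and let $\alpha>m/(\delta m-1)$. There is a constant $C=C(\delta,\alpha)$ with the following property. Every finite $(B,\delta)$-fragmentable graph $J$ whose closed neighbourhoods have at most $D$ vertices has an $(m+1)$-colouring with clustering $C(BD^m)^\alpha$.

*Proof.* **Parameters.** Note that $\delta m>1$. Put $\tau=\alpha\delta-1$. The assumption on α gives $\tau>1/(\delta m-1)>0$. Hence $\tau\delta m>1+\tau=\alpha\delta$, that is, $\alpha/\tau<m$.

For a constant $K\ge1$ to be chosen, set
$$A=32B(2D)^m,\qquad R=\lceil KA^\tau\rceil,\qquad L=(AR)^{1/\delta},\qquad \varepsilon=\frac1{8R},\qquad p=\frac{1+\ln(2LR)}{R}.$$
Since $A\le R^{1/\tau}$, we have $L\le R^{\alpha/\tau}$. Therefore
$$2emL\,p^m\le 2em\,R^{\alpha/\tau-m}\big(1+\ln(2R^{1+\alpha/\tau})\big)^m .$$
The right side tends to 0 as $R\to\infty$, and $R\ge K$. So we can fix $K$, depending only on δ and α, such that
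$$2emL\,p^m\le1. \tag{4}$$
In particular $p<1$. Moreover,
$$2L\le2(2K)^{1/\delta}A^\alpha\le C(BD^m)^\alpha$$
for a suitable $C=C(\delta,\alpha)$. It now suffices to find a colouring with clustering $2L$.

**Bands.** We have
$$BL^{-\delta}=\frac B{AR}=\frac{\varepsilon}{4(2D)^m}.$$
So Lemma 6 applies with $b=m$, and gives a function φ and bands $W_i$. Apply Lemma 7 to each nonempty band, using independent variables for different bands. This gives random sets $Z_i\subseteq W_i$.

Each vertex $v$ lies in exactly $m$ bands, namely those with $\varphi(v)-m<i\le\varphi(v)$. Let $E_v$ be the event that $v$ lies in none of the corresponding sets $Z_i$. By independence, $\Pr[E_v]\le p^m$.

By properties 3 and 4 of Lemma 7, $E_v$ shares underlying variables with at most $2mL$ of the events $E_{v'}$, counting itself. By (4) and the Local Lemma, there is an outcome in which the sets $Z_i$ cover $V(J)$. Fix such an outcome.

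**Colours.** For each vertex $v$, choose an index $i(v)$ with $v\in Z_{i(v)}$. Give $v$ the colour $i(v) \bmod (m+1)$.

Let $u,v$ be adjacent vertices of the same colour. If $i(u)<i(v)$, then
$$\varphi(v)\ge i(v)\ge i(u)+m+1\ge\varphi(u)+2,$$
which contradicts property 1 of Lemma 6. By symmetry, $i(u)=i(v)$. Thus every monochromatic component lies in a component of a single graph $J[Z_i]$, and so has at most $2L$ vertices. ∎

## 5. Induced sparsifiers and grids

The next lemma is one round of contraction, sparsification and uncontraction. It is a variant of the arguments in [11] and [4].

**Lemma 9.** Let $G$ have maximum degree at most Δ and treewidth $w$. Let $S\subseteq V(G)$ be such that every component of $G^2[S]$ has at most $\ell$ vertices, where $\ell\ge1$. Put $M=(\Delta+1)\ell$. Then every nonempty induced subgraph $G'$ of $G$ has an induced subgraph $G''$ such that

* every vertex of $S\cap V(G'')$ has degree at most 3 in $G''$, and
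* $\mathrm{tw}(G'')+1\ge\dfrac{\mathrm{tw}(G')+1}{M\lambda(w)}$.

*Proof.* **Contract.** Distinct components $Q$ of $G^2[S]$ are at distance at least 3 in $G$. So their closed neighbourhoods $N_G[Q]$ are pairwise disjoint, and each has at most $M$ vertices.

Partition $V(G')$ into the components of the graphs $G'[N_G[Q]\cap V(G')]$, together with singletons for all remaining vertices. Every part is connected in $G'$ and has at most $M$ vertices. Moreover,
$$\text{each } v\in S\cap V(G') \text{ lies in the same part as all its neighbours in } G'. \tag{5}$$

Let Γ be obtained from $G'$ by contracting each part to a vertex. It is a minor of $G$, so $\mathrm{tw}(\Gamma)\le w$. Replacing each vertex by its part in a tree decomposition of Γ shows that $\mathrm{tw}(G')+1\le M(\mathrm{tw}(\Gamma)+1)$.

**Sparsify.** By Theorem A, Γ has a subgraph $F$ of maximum degree at most 3 with
$$\mathrm{tw}(F)+1\ge\frac{\mathrm{tw}(\Gamma)+1}{\lambda(w)}\ge\frac{\mathrm{tw}(G')+1}{M\lambda(w)}.$$

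**Uncontract.** For each edge of $F$, choose an edge of $G'$ between the two corresponding parts, and call its ends *terminals*. Each part $P\in V(F)$ contains at most three terminals. Let $T_P\subseteq P$ be an inclusion-minimal nonempty set that contains these terminals and induces a connected graph.

We claim that $G'[T_P]$ has maximum degree at most 3. Given $v\in T_P$, take a shortest path in $G'[T_P]$ from $v$ to each terminal of $P$. By minimality, $v$ and these paths cover $T_P$. Each of the at most three paths contains at most one neighbour of $v$. This proves the claim.

Let $G''=G'\big[\bigcup_{P\in V(F)}T_P\big]$. It contains $F$ as a minor, which gives the treewidth bound. If $v\in S\cap T_P$, then by (5) all neighbours of $v$ in $G''$ lie in $T_P$. So $v$ has degree at most 3 in $G''$. ∎

**Proof of Theorem 2.** All implicit constants below are absolute.

Every induced subgraph of $G$ excludes the same $h$-vertex induced minor. By Theorem B and Lemma 4, $G$ is $(O(h^3\Delta^{1/2}),\tfrac12)$-fragmentable. By Lemma 5, $G^2$ is $(B,\tfrac12)$-fragmentable with $B=O(h^3\Delta^{2.5})$. Closed neighbourhoods in $G^2$ have at most $D=(\Delta+1)^2$ vertices.

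Apply Theorem 8 to $G^2$ with $\delta=\tfrac12$. Then $m=3$ and $m/(\delta m-1)=6$, so we may take $\alpha=6.1$. Since $BD^3=O(h^3\Delta^{8.5})$, we obtain a 4-colouring of $G^2$ with clustering
$$\ell=O(h^{18.3}\Delta^{51.85}).$$
Let $S_1,\dots,S_4$ be the colour classes, and let $M=(\Delta+1)\ell=O(h^{18.3}\Delta^{52.85})$.

Put $G_0=G$. For $j=1,\dots,4$, obtain $G_j$ from $G_{j-1}$ by Lemma 9 with $S=S_j$. Degrees do not increase when we pass to an induced subgraph, and the four classes cover $V(G)$. So $G^*=G_4$ has maximum degree at most 3. Finally,
$$\mathrm{tw}(G^*)+1\ge\frac{w+1}{M^4\lambda(w)^4},\qquad M^4=O(h^{74}\Delta^{212}).$$
This is the stated bound. ∎

**Proof of Theorem 1.** Let $G$ have maximum degree at most Δ and treewidth $w$, and suppose that it has no $k\times k$ grid as an induced minor. Apply Theorem 2 with $h=k^2$.

The resulting graph $G^*$ is an induced subgraph of $G$, so it also has no $k\times k$ grid as an induced minor. By Theorem C, $\mathrm{tw}(G^*)+1=O(k^{10})$. Hence
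$$w+1=O\big(k^{158}\Delta^{212}(\log_2(w+2))^C\big).$$
Since $C$ is absolute, $(\log_2(w+2))^C=O((w+1)^{0.01})$. Therefore
$$w+1=O\big((k^{158}\Delta^{212})^{1/0.99}\big)=O(k^{160}\Delta^{215}),$$
which proves the theorem. ∎

## 6. Asymptotic dimension

We use the following standard characterisation [3, Proposition 1.17]. A class of graphs has asymptotic dimension at most $m$ if and only if there is a function $f$ with this property: for every $G$ in the class and every $r\ge1$, the graph $G^r$ has an $(m+1)$-colouring in which any two vertices of the same monochromatic component are at distance at most $f(r)$ in $G^r$.

**Proof of Theorem 3.** Let $m=\lfloor1/\delta\rfloor+1$, let $G$ belong to the class, and let $r\ge1$. By Lemmas 4 and 5, $G^r$ is $(B_r,\delta)$-fragmentable, where $B_r$ depends only on $B,\delta,\Delta$ and $r$. Its closed neighbourhoods have at most $(\Delta+1)^r$ vertices.

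By Theorem 8, every finite induced subgraph of $G^r$ has an $(m+1)$-colouring with clustering $f(r)$, where $f(r)$ depends only on the same four parameters. Any violation of a clustering bound is witnessed by a finite set of vertices. So, by compactness, $G^r$ itself has such a colouring. A connected set with at most $f(r)$ vertices has diameter less than $f(r)$. This proves the upper bound.

For sharpness, let $d=\lfloor1/\delta\rfloor\ge1$. Take a bounded-degree graph quasi-isometric to the real hyperbolic space $\mathbb H^{d+1}$. Like $\mathbb H^{d+1}$, it has asymptotic dimension $d+1$. By Benjamini, Schramm and Timár [1], its $n$-vertex subgraphs have balanced separators of size $O(n^{1-1/d})$ if $d\ge2$, and of size $O(\log (n+1))$ if $d=1$. In both cases this is $O(n^{1-\delta})$. ∎

Combining Theorem 3 with Theorem B gives one more consequence. For every graph $H$ and every Δ, the class of $H$-induced-minor-free graphs of maximum degree at most Δ has asymptotic dimension at most 3.
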